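\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalheight=24 true cm, totalwidth=15 true cm]{geometry}
\usepackage{hyperref}

\title{On the iterated jet schemes of cones over smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\f}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\idb}{\mathfrak{b}}
\newcommand{\idc}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}
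\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\lel}{\operatorname{lel}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Mor}{\operatorname{Mor}}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be the affine cone over an arbitrary smooth complex hypersurface of degree $d\geq 2$ in $\P^{n-1}$ and let $r\geq 2$. We prove that the $r$-fold iterated jet schemes of $X$ are all of pure dimension if and only if $n\geq d^r$, and that they are then integral complete intersections. This settles, for these cones, a problem of Musta\c{t}\u{a}. The main step is to determine the log canonical threshold of the equations for quasi-maps from $\P^{r-1}$ to the hypersurface.
\end{abstract}

\section*{Introduction}

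The jet schemes $J_q(X)$, which parametrize the morphisms $\Spec\C[t]/(t^{q+1})\to X$, are well understood when the variety $X$ is locally a complete intersection. They are all irreducible exactly when $X$ has rational singularities (\cite{Mus01}) and, for normal $X$, they are all of pure dimension exactly when $X$ is log canonical (\cite{EM04}). Far less is known about the schemes $J_A(X)$ obtained by replacing $\C[t]/(t^{q+1})$ with a finite local algebra $A$ of higher embedding dimension. Among them are the truncated wedge schemes of \cite{Yue06} and the \emph{$r$-fold iterated jet schemes} $J_{q_1}(J_{q_2}(\ldots J_{q_r}(X)))$. The problem of understanding the irreducibility of iterated jet schemes of local complete intersections was raised by M.~Musta\c{t}\u{a} in his ICM address \cite[Section 5]{Mus14}.

That something new happens is already visible for the quadric cone $X$ given by $y_1y_2=y_3^2$. It has rational singularities, so its ordinary jet schemes are irreducible. Now take $A=\C[t_1,t_2]/(t_1,t_2)^4$, an algebra of dimension $10$ with maximal ideal $\m$. The jets centered at smooth points of $X$ form a family of dimension $20$. But every triple of elements of $\m^2$ solves the equation, and these triples form a family of dimension $21$.

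Cones over smooth hypersurfaces are the basic test case for the problem. Let $X\subseteq\A^n$ be defined by a form $f$ of degree $d$ with an isolated singularity. An elementary count like the one above shows that the $r$-fold iterated jet schemes of $X$ can all be of pure dimension only if
$$n\geq d^r.$$
The question is whether this inequality is also sufficient. For $r=1$ it is, because $X$ is then log canonical. The closest earlier result is due to Ishii, Sannai and Watanabe (\cite[Theorem 1.2]{ISW}). By reduction to positive characteristic, they show that the jet schemes of $X$ have rational singularities if $n\geq d^2$ and the coefficients of $f$ are algebraically independent. This gives the case $r=2$ for very general $f$.

We show that the answer is positive \emph{for every $r$ and every smooth hypersurface}. More precisely, if $r\geq2$ and $n\geq d^r$, then $J_A(X)$ is an integral complete intersection whenever $A$ has embedding dimension at most $r$, and it has rational singularities whenever $A$ has embedding dimension at most $r-1$ (Theorem \ref{theo: main}).

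We derive this from a global statement. Consider the scheme of all $n$-tuples $\f$ of forms of degree $e$ on $\P^m$ with $f(\f)=0$. For $n\geq d^{m+1}$ we prove that its log canonical threshold equals the number of its equations, and for $n>d^{m+1}$ that it has rational singularities (Theorem \ref{theo: quasimaps}). The bound does not depend on $e$ and cannot be lowered. For arbitrary smooth hypersurfaces, such mapping spaces have been studied with the circle method over function fields, starting with \cite{BV17}. For curves as the source, Glas \cite{Gla24} and Glas and Hase-Liu \cite{GHL24} obtain canonical and terminal singularities, with $n$ exponential in $d$. For $m\geq2$, irreducibility and the expected dimension are established, for $n$ sufficiently large, by Browning and Yamagishi \cite{BY25} and by Mishra \cite{Mis26}.

As in the circle method, our proof starts with Fourier inversion. However, we work over $\C$ and do not use Weyl differencing. The role of the exponential sum is played by the oscillatory integral
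$$\Omega(G)=\int_{\C^N}e^{2i\Re G(\f)}\,d\lambda(\f)$$
of a form $G$. This integral is a Hodge norm, so $-\log|\Omega|$ is plurisubharmonic by Griffiths' curvature computation \cite{Gri70}. Its singularities can therefore only get worse under degeneration, and we degenerate to sums of forms in separate variables. The degeneration retains only the equations whose index lies in $d\N^m$, a set of density $d^{-m}$. We recover the remaining equations by showing that the number of degrees of freedom can only drop when the index is shifted. Each retained equation contributes $\frac{n}{d}$, and this is the origin of the inequality $\frac{n}{d}\geq d^m$.

Several ingredients are adaptations of known ideas. The relation between the poles of $\int|G|^{2s}$ and Hodge theory goes back to Barlet \cite{Bar85} and Loeser \cite{Loe85}. The passage from plurisubharmonic functions to ideals follows Demailly and Koll\'ar \cite{DK01}. The shifting argument is the usual argument for leaders in differential algebra (\cite{Kol73}), and the link between volume estimates and rational singularities is in the spirit of Aizenbud and Avni \cite{AA16}.

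\medskip

The article is arranged as follows. Section \ref{sec: jets} fixes notation and recalls why $n\geq d^r$ is necessary. In Section \ref{sec: integral} we prove that $-\log|\Omega|$ is plurisubharmonic, and in Section \ref{sec: arcs} we bound its Lelong numbers along arcs. Section \ref{sec: quasimaps} contains the computation of the log canonical threshold. The last section applies it to iterated jet schemes.

\section{Jet schemes of cones} \label{sec: jets}

In this section we collect the facts about jets and thresholds that will be needed, and we prove the easy direction of the main theorem.

\subsection{Notation}

We work over $\C$ and fix an integer $d\geq 2$. The space of forms of degree $d$ on a vector space $E$ is denoted by $\cP(E)$, and $\cP_N=\cP(\C^N)$. A form is \emph{smooth} if its gradient vanishes only at the origin. The forms that are not smooth make up an irreducible hypersurface $D\subseteq\cP_N$. We write $\lambda$ for Lebesgue measure, and $a\lesssim b$ means that $a$ is at most a constant multiple of $b$.

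{\bf From now on $f\in\cP_n$ is a smooth form, $n\geq 2$, and $X\subseteq\A^n$ is the cone defined by $f$.}

A \emph{local algebra} is a commutative local $\C$-algebra $A$ of finite dimension. The scheme $J_A(X)$ is the subscheme of the vector space $A^n$ defined by the $\dim A$ coordinates of the equation $f(\f)=0$. It is a cone, so each of its irreducible components is a cone and contains the origin. The open subscheme $J_A(X\smallsetminus\{0\})$ is smooth of dimension $(n-1)\dim A$, and it is irreducible if $n\geq3$. The $r$-fold iterated jet schemes of $X$ are the schemes $J_A(X)$ with $A=\C[t_1,\ldots,t_r]/(t_1^{q_1+1},\ldots,t_r^{q_r+1})$. See \cite[Section 2]{Mus14} for these facts.

For a vector space $T$ we let $T[t]_q$ denote the space of polynomials in $t$ of degree less than $q$ with coefficients in $T$. We call its elements \emph{arcs}. For an arc $x$ and an ideal $\idc$ of the polynomial ring $\C[T]$, we write $\ord_x\idc$ for the least order of vanishing at $t=0$ of $P(x(t))$, where $P\in\idc$.

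\subsection{Recollection: Thresholds and multiplier ideals}

Let $\idc=(P_1,\ldots,P_k)$ be a non-zero ideal of $\C[T]$ and let $W\subseteq T$ be Zariski open. The \emph{log canonical threshold} $\lct_W(\idc)$ is the supremum of all $\tau$ such that $(\sum|P_j|^2)^{-\tau}$ is locally integrable on $W$. For $W=T$ we drop the subscript.

\begin{theo}[{\cite[Corollary 0.2]{Mus02}}] \label{theo: lct and jets}
We have
$$\lct_W(\idc)=\inf_{q\geq1}\ \frac{1}{q}\codim\big\{x\in T[t]_q\ \big|\ x(0)\in W,\ \ord_x\idc\geq q\big\}.$$
\end{theo}

\begin{theo}[{\cite[Theorem 0.1]{Mus01}}] \label{theo: rational}
A variety that is locally a complete intersection has rational singularities if and only if all its jet schemes are irreducible.
\end{theo}

The multiplier ideal of a plurisubharmonic function $w\not\equiv-\infty$ at a point consists of the holomorphic germs $g$ such that $|g|^2e^{-w}$ is integrable near that point. The following is a consequence of the Ohsawa--Takegoshi theorem. See \cite[Proposition 3.1]{Dem92} and \cite[Theorem 4.2 and its proof]{DK01}.

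\begin{theo}[Demailly] \label{theo: Demailly}
If $g_1,\ldots,g_k$ generate the multiplier ideal of $w$ at a point, then $e^{w}\lesssim\sum|g_j|^2$ near that point.
\end{theo}

\subsection{The necessary condition}

\begin{prop} \label{prop: necessary}
If all $r$-fold iterated jet schemes of $X$ are of pure dimension, then $n\geq d^r$.
\end{prop}
\begin{proof}
For $a\geq1$ let $A=\C[t_1,\ldots,t_r]/(t_1^{da},\ldots,t_r^{da})$, with maximal ideal $\m$. Since $J_A(X)$ is of pure dimension, its codimension in $A^n$ is $\dim A$. The subspace $(\m^a)^n$ has codimension $n\binom{a+r-1}{r}$, and $f$ maps it into $\m^{da}$, which has codimension $\binom{da+r-1}{r}$ in $A$. Thus $J_A(X)$ meets this subspace in a non-empty set of codimension at most
$$n\tbinom{a+r-1}{r}+\dim A-\tbinom{da+r-1}{r}$$
in $A^n$. It follows that $n\binom{a+r-1}{r}\geq\binom{da+r-1}{r}$. Now let $a\to\infty$.
\end{proof}

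\section{The oscillatory integral of a form} \label{sec: integral}

In this section we attach a number $\Omega(G)$ to every smooth form $G$. We compute its Gaussian averages and then show that $-\log|\Omega|$ is plurisubharmonic.

\subsection{Definition and first properties}

Let $\chi$ be a Schwartz function on $\C^N$ with $\chi(0)=1$. For $G\in\cP_N$ and $0<\ve\leq 1$ set
$$\Omega_\ve(G)=\int_{\C^N}\chi(\ve\f)\,e^{2i\Re G(\f)}\,d\lambda(\f).$$

\begin{lemma} \label{lemma: Omega}
For smooth $G$, the limit $\Omega(G)=\lim_{\ve\to0}\Omega_\ve(G)$ exists and does not depend on $\chi$. Moreover, $\Omega(G\circ g)=|\det g|^{-2}\Omega(G)$ for $g\in\GL_N$, and $\Omega(G_1\oplus G_2)=\Omega(G_1)\Omega(G_2)$ for a sum of smooth forms in separate variables.
\end{lemma}
\begin{proof}
The gradient of $\Re G$ has size comparable to $|\f|^{d-1}$, and the derivatives of order $j$ of $\chi(\ve\f)$ are $O(|\f|^{-j})$ uniformly in $\ve$. So, away from the origin, every integration by parts lowers the order of growth of the amplitude by $d$. After finitely many steps dominated convergence applies, and the limit does not involve $\chi$. The two formulas follow by using the cut-off functions $\chi\circ g$ and $\chi_1\otimes\chi_2$.
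\end{proof}

\begin{ex} \label{ex: quadrics}
Let $d=2$ and $\chi(\f)=e^{-|\f|^2}$. A unitary change of variables brings $G$ into the form $\sum s_j\f_j^2$ with $s_j\geq0$. Then $\Omega_\ve(G)=\prod\pi(\ve^4+4s_j^2)^{-1/2}$. As $\ve\to0$, this increases to $\Omega(G)=(\pi/2)^N|\det G|^{-1}$.
\end{ex}

\subsection{Gaussian averages}

Let $\nu=(\nu_1,\ldots,\nu_l)$ be a tuple of elements of $\cP_N$ and put $G_z=\sum z_j\nu_j$, where the $z_j$ are independent standard complex Gaussian variables. As $\E\, e^{2i\Re G_z(\f)}=e^{-|\nu(\f)|^2}$, one expects that
\begin{equation} \label{eq: average}
\E\,\Omega(G_z)=\int_{\C^N}e^{-|\nu(\f)|^2}\,d\lambda(\f).
\end{equation}
The next lemma justifies this. We write $\angle(y,y')$ for the angle between the complex lines through $y$ and $y'$, and we take $|\chi|\leq 1$.

\begin{lemma} \label{lemma: average}
Assume that $\{|\nu|\leq1\}$ has finite volume and that, for some $b>2N/d$,
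\begin{equation} \label{eq: spread}
\vol\big\{\f\ \big|\ 0<|\nu(\f)|\leq1,\ \sin\angle(\nu(\f),y)\leq\theta\big\}\lesssim\theta^{2b}
\end{equation}
uniformly in $y\neq0$ and $0<\theta\leq1$. If $\Omega_\ve(G_z)$ converges almost surely, with limit $\Omega(G_z)$, then (\ref{eq: average}) holds.
\end{lemma}
\begin{proof}
Let $\mu=\nu_*\lambda$ and $\kappa=N/d$. By homogeneity, the ball of radius $\rho$ about the origin has $\mu$-measure a constant times $\rho^{2\kappa}$. For $|y|\geq2$, every point $y'$ of the unit ball about $y$ satisfies $|y'|\leq2|y|$ and $\sin\angle(y',y)\leq2/|y|$. By (\ref{eq: spread}) and homogeneity, this ball has measure $\lesssim|y|^{2\kappa-2b}$. Therefore
$$\E\,|\Omega_\ve(G_z)|^2\leq\iint e^{-|y-y'|^2}d\mu(y')\,d\mu(y)\lesssim\int(1+|y|)^{2\kappa-2b}\,d\mu(y),$$
which is finite because $b>2\kappa$. So the $\Omega_\ve(G_z)$ are uniformly integrable, and we may let $\ve\to0$ in $\E\,\Omega_\ve(G_z)=\int\chi(\ve\f)e^{-|\nu(\f)|^2}d\lambda(\f)$.
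\end{proof}

\subsection{Plurisubharmonicity}

In the following three lemmas we assume that $d\geq3$ and $N=kd$ with $k\geq3$, and we take $\chi(\f)=e^{-|\f|^{2d}}$. For $G\in\cP_N$, let $Y_G\subseteq\P^{N-1}$ be its zero locus. On $\P^{N-1}$ we consider the function $\|G\|=|G(\f)|/|\f|^d$ and the rational differential form
$$\omega_G=G^{-k}\sum_j(-1)^j\f_j\,d\f_1\wedge\ldots\wedge\widehat{d\f_j}\wedge\ldots\wedge d\f_N.$$

\begin{lemma} \label{lemma: residue}
If $Y_{G_0}$ has at most ordinary double points, then $\Omega_\ve$ converges uniformly on a neighborhood of $G_0$. Moreover, there is a constant $c_1\neq0$ such that for all smooth $G$
$$\Omega(G)=c_1\operatorname*{Res}_{s=0}\int_{\P^{N-1}}\|G\|^{2s}\,\omega_G\wedge\overline{\omega_G}.$$
\end{lemma}
\begin{proof}
On a standard chart write $\f=\tau\cdot(1,x)$, $w=\tau^d$, $g(x)=G(1,x)$ and $a(x)=(1+|x|^2)^d$. A partition of unity on $\P^{N-1}$ expresses $\Omega_\ve(G)$ as a finite sum of terms
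\begin{equation} \label{eq: chart}
\frac1d\iint\rho(x)\,e^{2i\Re(wg(x))-\ve^{2d}|w|^2a(x)}\,|w|^{2k-2}\,d\lambda(w)\,d\lambda(x)
\end{equation}
with $\rho$ smooth of compact support. We can arrange that, for all $G$ close to $G_0$, on a neighborhood of the support of $\rho$ the function $g$ either (a) has no zero, or (b) has no critical point, or (c) has a single critical point, which is non-degenerate.

In case (a) we first integrate over $w$. The result is a derivative of a Gaussian of variance $\ve^{2d}a(x)$, evaluated at $g(x)\neq0$, and it tends to zero uniformly. In cases (b) and (c) we first integrate over $x$. The amplitude $\rho\, e^{-\ve^{2d}|w|^2a}$ and each of its $x$-derivatives are bounded independently of $\ve$ and $w$. By the method of stationary phase in $2(N-1)$ real variables (\cite[Section 7.7]{Hor}), the inner integral is $O((1+|w|)^{-(N-1)})$, uniformly in $\ve$ and $G$. Since $N>2k+1$, the integral over $w$ converges uniformly. This proves the first claim.

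If $G$ is smooth, only (a) and (b) are needed. In case (b), the push-forward of $\rho\lambda$ under $g$ has a smooth compactly supported density $h(z)$. By Fourier inversion the limit of (\ref{eq: chart}) is $\frac{\pi^2}{d}(-\partial_z\partial_{\bar z})^{k-1}h(0)$. On the other hand, $\int|z|^{2s-2k}h(z)\,d\lambda(z)$ has at most a simple pole at $s=0$, with residue $\pi(\partial_z\partial_{\bar z})^{k-1}h(0)/(k-1)!^2$. On the chart we have $\omega_G=\pm g^{-k}dx$ and $\|G\|^{2s}=|g|^{2s}a^{-s}$. The factor $a^{-s}$ does not change the residue at a simple pole, and the terms of type (a) have no pole. The formula follows.
\end{proof}

\begin{lemma} \label{lemma: Hodge}
On $\cP_N\smallsetminus D$ the function $\Omega$ has no zero and $-\log|\Omega|$ is plurisubharmonic.
\end{lemma}
\begin{proof}
Let $G$ be smooth and $Y=Y_G$. Let $\mathcal{A}$ be the complex of smooth differential forms on $\P^{N-1}\smallsetminus Y$ that are locally the quotient of a smooth form by a power of a local equation $g$ of $Y$. For $\alpha,\alpha'\in\mathcal{A}$ of degree $N-1$ set
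$$B(\alpha,\alpha')=\operatorname*{Res}_{s=0}\int\|G\|^{2s}\alpha\wedge\overline{\alpha'}.$$
As $Y$ is smooth, the integral of $\|G\|^{2s}$ against a form that is locally $g^{-i}\bar g^{-j}$ times a smooth form continues meromorphically in $s$, with at most simple poles. If $\alpha'$ is closed and $\beta\in\mathcal{A}$, then Stokes' theorem gives
$$\int\|G\|^{2s}\,d\beta\wedge\overline{\alpha'}=-s\int\|G\|^{2s}\,d\log\|G\|^2\wedge\beta\wedge\overline{\alpha'},$$
and so $B(d\beta,\alpha')=0$. Likewise $B(\alpha',d\beta)=0$.

By Leray's reduction of the order of a pole (\cite{Ler59}), there is a $\beta\in\mathcal{A}$ such that $\alpha=\omega_G-d\beta$ is locally of the form $\frac{dg}{g}\wedge\alpha_1+\alpha_2$ with $\alpha_1,\alpha_2$ smooth. The forms $\alpha_1|_Y$ glue to a representative of the residue class $v_G\in H^{N-2}_{\mathrm{prim}}(Y,\C)$ of $\omega_G$. In $\alpha\wedge\overline{\alpha}$ only the term containing $dg\wedge d\bar g/|g|^2$ fails to be locally integrable. Hence $B(\omega_G,\omega_G)=B(\alpha,\alpha)$ is a non-zero constant times $\int_Y\alpha_1\wedge\overline{\alpha_1}$. By Lemma \ref{lemma: residue},
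$$\Omega(G)=c_2\int_Yv_G\wedge\overline{v_G},$$
where $c_2\neq0$ depends only on $N$ and $d$.

By Griffiths' theorem (\cite{Gri69}), the residues of rational top forms with a pole of order at most $j$ span $F^{N-1-j}H^{N-2}_{\mathrm{prim}}(Y)$, and the corresponding graded piece is the part of degree $jd-N$ of the Jacobian ring of $G$. With $p=N-1-k$ this gives $F^{p+1}=0$ and $F^p=H^{p,k-1}_{\mathrm{prim}}=\C v_G\neq0$. By the Hodge--Riemann relations, a constant multiple $\langle\ ,\ \rangle$ of the above pairing is Hermitian, positive definite on $H^{p,k-1}_{\mathrm{prim}}$ and negative definite on $H^{p-1,k}_{\mathrm{prim}}$, and these two spaces are orthogonal. In particular $\Omega(G)\neq0$.

Now let $G$ depend holomorphically on a parameter $z$ and trivialize the cohomology locally. Then $v=v_G$ is holomorphic in $z$. Its derivative $v'$ is the residue of a form with a pole of order at most $k+1$. So $v'=\mu v+v''$ with $\mu\in\C$ and $v''\in H^{p-1,k}_{\mathrm{prim}}$. Consequently
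$$\partial_z\partial_{\bar z}\log\langle v,v\rangle=\frac{\langle v',v'\rangle\langle v,v\rangle-|\langle v',v\rangle|^2}{\langle v,v\rangle^2}=\frac{\langle v'',v''\rangle}{\langle v,v\rangle}\leq0.\qedhere$$
\end{proof}

To extend $-\log|\Omega|$ across $D$, we have to exclude that $\Omega$ vanishes along $D$.

\begin{lemma} \label{lemma: nodal}
The function $-\log|\Omega|$ is bounded above near some point of $D$.
\end{lemma}
\begin{proof}
Write $\f=(y,x)\in\C\times\C^{N-1}$ and let $\nu(\f)=(y^{d-j}x^{\otimes j})_{2\leq j\leq d}$. The components of $\nu$ span the forms that are singular at $(1:0:\ldots:0)$. By Bertini's theorem, this point is almost surely the only singular point of $Y_{G_z}$, and it is almost surely an ordinary double point. So $\Omega_\ve(G_z)$ converges almost surely by Lemma \ref{lemma: residue}.

We check the other hypotheses of Lemma \ref{lemma: average}. The set $\{|\nu|\leq1\}$ is contained in $\{|x|\leq1,\ |y|^{d-2}|x|^2\leq1\}$, which has finite volume because $(d-2)(N-1)>2$. For $x,x'\neq 0$ we have $\angle(x^{\otimes j},x'^{\otimes j})\geq\angle(x,x')$ for all $j$, and hence $\angle(\nu(y,x),\nu(y',x'))\geq\angle(x,x')$. Thus on the set in (\ref{eq: spread}) the point $[x]\in\P^{N-2}$ is confined to a ball of radius $O(\theta)$. Since $\{|\nu|\leq1\}$ is invariant under unitary transformations of $x$, we obtain (\ref{eq: spread}) with $b=N-2>2k$.

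Therefore $\E\,\Omega(G_z)>0$. So there is a form $G_0\in D$ with one ordinary double point at which $\lim\Omega_\ve$ does not vanish. By Lemma \ref{lemma: residue} this limit is continuous near $G_0$.
\end{proof}

We now return to arbitrary $d\geq2$ and $N\geq1$.

\begin{theo} \label{theo: psh}
There is a plurisubharmonic function $u$ on $\cP_N$ with $e^{-u}=|\Omega|$ on $\cP_N\smallsetminus D$. It is finite and continuous outside $D$. For all forms, all $g\in\GL_N$ and all $\tau\in\C^\times$ we have
$$u(G\circ g)=u(G)+\log|\det g|^2,\quad u(\tau G)=u(G)+\tfrac{N}{d}\log|\tau|^2,\quad u(G_1\oplus G_2)=u(G_1)+u(G_2).$$
\end{theo}
\begin{proof}
For $d=2$ we can take $u=\log|\det G|$ plus a constant, by Example \ref{ex: quadrics}. Let $d\geq3$, and assume first that $N=kd$ with $k\geq3$. Call a smooth point of $D$ \emph{good} if $u=-\log|\Omega|$ is bounded above near it. By Lemma \ref{lemma: Hodge}, $u$ extends plurisubharmonically across the good points. These form an open subset of the smooth locus of $D$, which is non-empty by Lemma \ref{lemma: nodal}.

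This subset is also closed, by the following Hartogs-type argument. Near a point of its closure, choose coordinates $(w,z)$, valid on a neighborhood of $\{|w|\leq1,\ |z|\leq1\}$, such that $D=\{z=0\}$, the origin is good and the given point has $|w|<1$. Let $0<|w_0|<1$ and $0<|z_0|<1$. Write $z_0=\tau|w_0|^j$ with $j\in\N$ and $|w_0|\leq|\tau|\leq1$. The disc
$$\zeta\mapsto(\zeta w_0/|w_0|,\ \tau\zeta^j),\qquad|\zeta|\leq1,$$
passes through $(w_0,z_0)$ and meets $D$ at most in the origin. Its boundary lies in the compact set $\{|w|=1,\ |w_0|\leq|z|\leq1\}$, which is disjoint from $D$. By the maximum principle, $u(w_0,z_0)$ is bounded above as long as $|w_0|$ stays away from zero. So all points $(w,0)$ with $|w|<1$ are good.

As $D$ is irreducible, all its smooth points are good. Plurisubharmonic functions extend across analytic sets of codimension two, so $u$ extends to $\cP_N$.

For general $N$, fix a smooth form $G'$ in additional variables such that the total number of variables is $kd$ with $k\geq3$. By Lemma \ref{lemma: Omega}, $\Omega(G')\neq0$ and we can take $u(G)=u(G\oplus G')+\log|\Omega(G')|$.

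The three identities hold for smooth forms by Lemma \ref{lemma: Omega}. They hold everywhere because plurisubharmonic functions that agree almost everywhere are equal.
\end{proof}

\section{Lelong numbers along arcs} \label{sec: arcs}

In this section we show how to find, in a given family of arcs of forms, a member along which $u$ is not very singular. The bounds only involve the dimensions of the successive fibres of the family.

\begin{defi}
For a holomorphic germ $G\colon(\C,0)\to\cP_N$, let $\lel(G)\in[0,\infty]$ be the Lelong number of $t\mapsto u(G(t))$ at $0$, normalized so that $\log|t|^2$ has Lelong number $1$.
\end{defi}

By Theorem \ref{theo: psh}, $\lel$ is invariant under $\GL_N$ and additive on sums in separate variables. Moreover $\lel(t^jG)=\frac{N}{d}j+\lel(G)$, and $\lel(G)=0$ if $G(0)$ is smooth. For $N=0$ we set $\lel=0$.

\subsection{Degeneration}

\begin{lemma} \label{lemma: semicontinuity}
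Let $G(z,t)$ be a holomorphic germ $(\C^2,0)\to\cP_N$. Then there are arbitrarily small $z\neq0$ with $\lel(G(z,\cdot))\leq\lel(G(0,\cdot))$.
\end{lemma}
\begin{proof}
We may assume that the right-hand side is finite. Choose a constant $K$ such that $v=u\circ G-K$ is negative on a small bidisc. The function
$$z\mapsto\max_{|t|=\rho}v(z,t)\big/|\log\rho^2|$$
is subharmonic and negative, and it tends to $-\lel(G(z,\cdot))$ as $\rho\to0$. By the mean value inequality and Fatou's lemma, the mean of $\lel(G(z,\cdot))$ over any small circle about $z=0$ is at most $\lel(G(0,\cdot))$.
\end{proof}

Let $Z$ be a non-empty locally closed subset of pure dimension of a vector space. Its \emph{asymptotic cone} $Z^\infty$ is the fibre over $\tau=0$ of the closure of $\{(\tau,\tau z)\ |\ \tau\in\C^\times,\ z\in Z\}$. It is closed, of pure dimension $\dim Z$, and contained in every linear subspace that contains $Z$. If the closure of $Z$ is a cone, then $Z^\infty$ equals this closure.

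\begin{lemma} \label{lemma: one step}
Let $E=E'\oplus E''$ and $G\in\cP(E)[t]_q$. Let $Z\subseteq\cP(E'')[t]_q$ be as above and $x\in Z^\infty$. Then there is an $H\in Z$ with
$$\lel(G+H)\leq\lel(G|_{E'})+\lel(x).$$
\end{lemma}
\begin{proof}
By curve selection there are an integer $b\geq1$ and a holomorphic germ $y\colon(\C,0)\to\cP(E'')[t]_q$ such that $y(0)=x$ and $H_z=z^{-db}y(z)\in Z$ for $z\neq0$. Consider the family of arcs
$$G(\f',z^b\f'')+y(z)(\f''),\qquad(\f',\f'')\in E'\oplus E''.$$
For $z\neq0$ it is obtained from $G+H_z$ by a linear change of variables. For $z=0$ it is $G|_{E'}\oplus x$. So the claim follows from Lemma \ref{lemma: semicontinuity}.
\end{proof}

\subsection{Triangular families}

\begin{defi}
Let $T=T_1\oplus\ldots\oplus T_l$ and $E=E_1\oplus\ldots\oplus E_k$. A linear map $T\to\cP(E)$, $H\mapsto G_H$, is \emph{triangular} with \emph{pivots} $i_1<\ldots<i_k$ if, for every $j$, we have $T_{i_j}=\cP(E_j)$ and the restriction of $G_H$ to $E_1\oplus\ldots\oplus E_j$ is the sum of $H_{i_j}$ and a form that only depends on $H_1,\ldots,H_{i_j-1}$.
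\end{defi}

Let $C\subseteq T[t]_q$ be irreducible and locally closed. Let $C_i$ be the closure of its projection to $(T_1\oplus\ldots\oplus T_i)[t]_q$ and set $\ell_i=\dim C_i-\dim C_{i-1}$. Thus $\ell_i$ is the number of degrees of freedom in $H_i$ once $H_1,\ldots,H_{i-1}$ are given. By the theorem on the dimension of fibres, we can choose dense open subsets $C_i^\circ\subseteq C_i$, with $C_l^\circ\subseteq C$, such that every $C_i^\circ$ maps onto $C_{i-1}^\circ$ with fibres of pure dimension $\ell_i$. We regard these fibres as subsets of $T_i[t]_q$ and call them the \emph{fibres of $C$ at $i$}.

\begin{prop} \label{prop: triangular}
Let $H\mapsto G_H$ be triangular. Assume that, for every $j$ and every fibre $Z$ of $C$ at $i_j$, the cone $Z^\infty$ contains an arc $x$ with $\lel(x)\leq\psi_j$. Then there is an $H\in C$ with $\lel(G_H)\leq\psi_1+\ldots+\psi_k$.
\end{prop}
\begin{proof}
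We choose $H_1,H_2,\ldots$ one after the other, each in the fibre determined by its predecessors. If $i$ is not a pivot, any choice will do. If $i=i_j$, then the restriction of $G_H$ to $E_1\oplus\ldots\oplus E_j$ is $G+H_i$, where $G$ is already determined. The restriction of $G$ to $E_1\oplus\ldots\oplus E_{j-1}$ is that of $G_H$, and by induction its Lelong number is at most $\psi_1+\ldots+\psi_{j-1}$. By Lemma \ref{lemma: one step} we can choose $H_i$ with $\lel(G+H_i)\leq\psi_1+\ldots+\psi_j$.
\end{proof}

\begin{cor} \label{cor: Fermat}
An irreducible closed subset $C\subseteq\cP_n[t]_q$ of codimension $\delta<q$ contains an arc $x$ with $\lel(x)\leq\delta/d$.
\end{cor}
\begin{proof}
Decompose $\C^n$ into the coordinate axes and $\cP_n$ into the lines spanned by the monomials in $y_1,\ldots,y_n$. Order the monomials so that, for every $j$, those in $y_1,\ldots,y_j$ form an initial segment ending with $y_j^d$. Then the identity map of $\cP_n$ is triangular, with pivots the $y_j^d$. The numbers $\delta_j=q-\ell_{i_j}$ have sum at most $\delta$. A closed subset of $\C[t]_q$ of codimension $\delta_j<q$ contains a polynomial $a$ of order at most $\delta_j$ at $t=0$, and $\lel(ay_j^d)=\ord(a)/d$. So we can take $\psi_j=\delta_j/d$ in Proposition \ref{prop: triangular}.
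\end{proof}

The next corollary is where the smoothness of $f$ is used. For $0\leq h<q$ set
$$\Lambda_h=\C[t]_q\cdot f+t^h\cP_n[t]_{q-h}\subseteq\cP_n[t]_q$$
and
$$\psi_h(\delta)=\tfrac nd\min\{\delta,h\}+\tfrac1d\max\{\delta-h,0\}.$$

\begin{cor} \label{cor: block}
Let $Z\subseteq\Lambda_h$ be a non-empty closed subset of pure codimension $\delta<q$ in $\Lambda_h$. Then $Z$ contains an arc $x$ with $\lel(x)\leq\psi_h(\delta)$.
\end{cor}
\begin{proof}
Let $j$ be the least order at $t=0$ of an element of $Z$, and assume first that $j<h$. The arcs in $\Lambda_h$ that are divisible by $t^j$ form a subspace of codimension $j$, so $j\leq\delta$. An element $x\in Z$ of order $j$ equals $t^j(\tau f+O(t))$ with $\tau\neq0$. As $f$ is smooth, $\lel(x)=\frac ndj\leq\psi_h(\delta)$.

Otherwise $Z=t^hZ'$, where $Z'$ has codimension $\delta-h$ in $\cP_n[t]_{q-h}$. Now apply Corollary \ref{cor: Fermat} to a component of $Z'$.
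\end{proof}

\section{The log canonical threshold of the space of quasi-maps} \label{sec: quasimaps}

In this section we fix $m,e\geq1$ and assume that $n\geq d^{m+1}$. Let $S_j$ be the space of forms of degree $j$ in $x_0,\ldots,x_m$, and set
$$\Delta=\{\alpha\in\N^m\ |\ |\alpha|\leq e\},\qquad\Gamma=\{\gamma\in\N^m\ |\ |\gamma|\leq de\},\qquad N=n|\Delta|,\qquad M=|\Gamma|.$$
Putting $x_0=1$, we write an element of $S_e^n=\C^N$ as $\f=\sum_{\alpha\in\Delta}\f_\alpha x^\alpha$ with $\f_\alpha\in\C^n$. Then $f(\f)=\sum_{\gamma\in\Gamma}F_\gamma(\f)x^\gamma$ with $F_\gamma\in\cP_N$. The ideal $I=(F_\gamma\ |\ \gamma\in\Gamma)$ defines the cone $Q\subseteq\A^N$ of \emph{quasi-maps} of degree $e$ from $\P^m$ to the hypersurface $f=0$. Our goal is to prove that $\lct(I)=M$.

\subsection{The dual space}

Let $V=\cP_n\otimes S_{de}^*$. Its elements are the tuples $H=(H_\gamma)_{\gamma\in\Gamma}$ with $H_\gamma\in\cP_n$. We define $G_H\in\cP_N$ by
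$$G_H(\f)=\sum_{\gamma\in\Gamma}\big(\text{coefficient of $x^\gamma$ in }H_\gamma(\f)\big).$$
The map $H\mapsto G_H$ is equivariant for the natural actions of $\GL_{m+1}$.

We order $\Delta$ and $\Gamma$ lexicographically. If $\beta_1,\ldots,\beta_d\leq\alpha$, then $\beta_1+\ldots+\beta_d\leq d\alpha$, with equality only if all $\beta_i$ equal $\alpha$. Hence $H\mapsto G_H$ is triangular, with pivots $d\alpha$ $(\alpha\in\Delta)$.

For general $H$, the form $G_H$ is smooth. Indeed, with the notation of Lemma \ref{lemma: one step}, if $G$ is a form with $G|_{E'}$ smooth, then $G(\f',z\f'')+f(\f'')$ is smooth for small $z$, and so is $G+z^{-d}f$ for small $z\neq0$. Choosing the $H_{d\alpha}$ successively as large multiples of $f$ thus yields a smooth $G_H$. It follows that
$$u_V(H)=u(G_H)$$
is a plurisubharmonic function on $V$, and that $e^{-u_V(H)}=|\Omega(G_H)|$ almost everywhere. An element of $\GL_{m+1}$ changes $u_V$ by an additive constant.

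Extend $f$ to a basis $f,f_1,\ldots,f_c$ of $\cP_n$ and note that $c\geq n$. We write
$$H_\gamma=\xi_\gamma f+\sum_{j=1}^c\zeta_{\gamma,j}f_j,$$
so that $(\xi,\zeta)$ are coordinates on $V$. The ideal $\idb\subseteq\C[V]$ generated by the $\zeta_{\gamma,j}$ is invariant under $\GL_{m+1}$. Finally, we set
$$\sigma=(c+1)M-\tfrac Nd>0\qquad\text{and}\qquad\eta=\tfrac nd-d^m\geq0.$$

\subsection{Invariant families of arcs}

Let $C\subseteq V[t]_q$ be irreducible, closed and invariant under $\GL_{m+1}$. In particular, $C$ is a cone. As in Section \ref{sec: arcs}, let $\ell_\gamma$ be the dimension of the fibres of $C$ at $\gamma$. We write $\one_i$ for the $i$-th unit vector of $\N^m$.

\begin{lemma} \label{lemma: shift}
\begin{enumerate}
\item[(i)] If $\gamma,\gamma+\one_i\in\Gamma$, then $\ell_{\gamma+\one_i}\leq\ell_\gamma$.
\item[(ii)] If $H_0(0)=0$ for all $H\in C$, then $H(0)=0$ for all $H\in C$.
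\end{enumerate}
\end{lemma}
\begin{proof}
The element $x_i\partial/\partial x_0$ of the Lie algebra of $\GL_{m+1}$ gives a derivation $\partial_i$ of the function field of $C$. Applied to the coordinates of $H_\gamma$, it satisfies
$$\partial_iH_\gamma=(de-|\gamma|)H_{\gamma+\one_i},$$
where the right-hand side is zero if $|\gamma|=de$. This implies (ii).

Let $K_\gamma$ be the subfield generated by the coordinates of the $H_\beta$ with $\beta<\gamma$. Then $\ell_\gamma$ is the transcendence degree of $K_\gamma(H_\gamma)$ over $K_\gamma$. The lexicographic order is compatible with addition, so $K_{\gamma+\one_i}$ contains $K_\gamma(H_\gamma)$ and $\partial_iK_\gamma$. Choose a transcendence basis $y_1,\ldots,y_{\ell_\gamma}$ of $K_\gamma(H_\gamma)$ over $K_\gamma$ among the coordinates of $H_\gamma$. If $y$ is any coordinate of $H_\gamma$, then applying $\partial_i$ to its minimal equation over $K_\gamma(y_1,\ldots,y_{\ell_\gamma})$ shows that
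$$\partial_iy\in K_{\gamma+\one_i}(\partial_iy_1,\ldots,\partial_iy_{\ell_\gamma}).$$
As $|\gamma|<de$, the elements $\partial_iy$ are non-zero multiples of the coordinates of $H_{\gamma+\one_i}$. This proves (i).
\end{proof}

\begin{prop} \label{prop: key}
Assume that $\codim C<q$ and that $H(0)\neq0$ for some $H\in C$. Let $h$ be the minimum of $\ord_H\idb$ on $C$. Then there is an $H\in C$ with $\ord_H\idb=h$ and
$$\lel(G_H)\leq\tfrac1d\codim C,\qquad\lel(G_H)+(\sigma+\eta)h\leq\codim C.$$
\end{prop}
\begin{proof}
Since $\codim C<q$, we have $h<q$. For $H\in C$, all $H_\gamma$ lie in $\Lambda_h$, which has codimension $ch$ in $\cP_n[t]_q$. With $\delta_\gamma=\dim\Lambda_h-\ell_\gamma\geq0$ we obtain
\begin{equation} \label{eq: codim}
\codim C=\sum_{\gamma\in\Gamma}(ch+\delta_\gamma).
\end{equation}
We apply Proposition \ref{prop: triangular} to the dense open subset of $C$ on which $\ord_H\idb=h$. By Corollary \ref{cor: block}, at the pivot $d\alpha$ we can take $\psi_\alpha=\psi_h(\delta_{d\alpha})$.

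If $h>0$, we can do better at the first pivot and take $\psi_0=0$. Indeed, the asymptotic cone of the fibre at $0$ is the closure of the projection of $C$ to the component $H_0$, because $C$ is a cone. By Lemma \ref{lemma: shift} (ii), it contains an arc $x$ with $x(0)\neq0$. As $h>0$, the form $x(0)$ is a multiple of $f$, and so $\lel(x)=0$.

We thus find an $H\in C$ with $\ord_H\idb=h$ and $\lel(G_H)\leq\sum_{\alpha\in\Delta}\psi_\alpha$. Since $\psi_h(\delta)\leq(ch+\delta)/d$, the first inequality follows from (\ref{eq: codim}).

For the second one, we distribute $\Gamma$ among the pivots. For $\alpha\in\Delta$ let $\Gamma_\alpha$ be the set of all $\gamma\in\Gamma$ with $\lfloor\gamma_i/d\rfloor=\alpha_i$ for all $i$, and let $b_\alpha=|\Gamma_\alpha|$. The $\Gamma_\alpha$ form a partition of $\Gamma$, and $1\leq b_\alpha\leq d^m\leq\frac nd$. By Lemma \ref{lemma: shift} (i) we have $\delta_{d\alpha}\leq\delta_\gamma$ for $\gamma\in\Gamma_\alpha$. Distinguishing the cases $\delta\leq h$ and $\delta>h$, one checks that
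$$\psi_h(\delta)\leq b\delta+(\tfrac nd-b)h\qquad\text{for }1\leq b\leq\tfrac nd.$$
Therefore
$$\psi_\alpha\leq\sum_{\gamma\in\Gamma_\alpha}\delta_\gamma+(\tfrac nd-b_\alpha)h.$$
For $\alpha=0$ we may subtract $\eta h$ from the right-hand side. This is trivial if $h=0$. If $h>0$, it holds because $\psi_0=0$ and $\frac nd-b_0\geq\eta$. Summing over $\alpha$ and using (\ref{eq: codim}), we conclude that
$$\lel(G_H)\leq\sum_{\gamma\in\Gamma}\delta_\gamma+(\tfrac Nd-M-\eta)h=\codim C-(\sigma+\eta)h.\qedhere$$
\end{proof}

\begin{cor} \label{cor: integrable}
For $0\leq s<\sigma+\eta$, the function $e^{-u_V}|\zeta|^{-2s}$ is locally integrable on $V\smallsetminus\{0\}$.
\end{cor}
\begin{proof}
Increasing $s$ if necessary, we may assume that it is rational. Let $\theta=s/(\sigma+\eta)<1$ and define $\tau>1$ by $\tau^{-1}=\theta+(1-\theta)/d$. A convex combination of the two inequalities of Proposition \ref{prop: key} gives
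\begin{equation} \label{eq: convex}
\lel(G_H)+sh\leq\tau^{-1}\codim C.
\end{equation}

Let $p\geq1$ be an integer with $ps\in\N$. Let $\ida\subseteq\C[V]$ be the ideal of all $P$ such that $|P|^2e^{-pu_V}$ is locally integrable. It is invariant under $\GL_{m+1}$. Since $e^{-pu_V}$ is homogeneous, the homogeneous components of an element of the multiplier ideal of $pu_V$ at the origin lie in $\ida$. So $\ida$ generates this multiplier ideal. Let $P_1,\ldots,P_k$ be homogeneous generators of $\ida$ and $|P|^2=\sum|P_j|^2$. By Theorem \ref{theo: Demailly} we have $e^{pu_V}\lesssim|P|^2$ near the origin and hence, by homogeneity, on every bounded set. Thus, for every arc $H$,
\begin{equation} \label{eq: ord and lel}
\ord_H\ida\leq p\lel(G_H).
\end{equation}

We claim that $\idc=\ida\idb^{ps}$ satisfies $\lct_{V\smallsetminus\{0\}}(\idc)\geq\tau/p$. Let $j\geq1$ and let $C'$ be an irreducible component of $\{H\in V[t]_j\ |\ \ord_H\idc\geq j\}$ on which $H(0)$ is not identically zero. As $\GL_{m+1}$ is connected and preserves $\idc$, it preserves $C'$. Let $C$ be the preimage of $C'$ in $V[t]_q$, where $q>\max\{j,\codim C'\}$. For the arc $H\in C$ provided by Proposition \ref{prop: key}, the inequalities (\ref{eq: ord and lel}) and (\ref{eq: convex}) give
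$$j\leq\ord_H\idc\leq p\,(\lel(G_H)+sh)\leq p\tau^{-1}\codim C'.$$
So the claim follows from Theorem \ref{theo: lct and jets}.

Fix $1<\tau'<\tau$. In the factorization
$$\big(e^{-u_V}|\zeta|^{-2s}\big)^p=\big(|P|^2e^{-pu_V}\big)\cdot\big(|P|^2|\zeta|^{2ps}\big)^{-1},$$
the first factor is locally in $L^1$ and the second is locally in $L^{\tau'/p}$ on $V\smallsetminus\{0\}$. By H\"older's inequality, $e^{-u_V}|\zeta|^{-2s}$ is locally in $L^{p\tau'/(p+\tau')}$ there. For large $p$ this exponent exceeds $1$.
\end{proof}

\subsection{The threshold}

\begin{prop} \label{prop: volume}
For every $\ve>0$ we have
$$\vol\big\{\f\in\C^N\ \big|\ |\f|\leq1,\ |F(\f)|\leq\rho\big\}\lesssim\rho^{2M-\ve}\qquad(0<\rho\leq1),$$
where $F=(F_\gamma)_{\gamma\in\Gamma}$. If $n>d^{m+1}$, this also holds for $\ve=0$.
\end{prop}
\begin{proof}
Let $F'$ be the tuple of the coefficients of $f_1(\f),\ldots,f_c(\f)$, so that $G_H=\xi\cdot F+\zeta\cdot F'$. We first show that (\ref{eq: average}) holds for $\nu=(\rho^{-1}F,F')$. For $d=2$ this follows from Example \ref{ex: quadrics} by monotone convergence.

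Let $d\geq3$. Identify $\f$ with the polynomial $\sum_i\f^{(i)}(x)y_i\in\C[x,y]$, where the $\f^{(i)}\in S_e$ are the entries of $\f$. Up to a linear isomorphism of the target, $\nu$ is the map $\f\mapsto\f^d$. It vanishes only at the origin, so $\{|\nu|\leq1\}$ is bounded. If $\f^d$ is proportional to $\f'^d$ or to $\f^{d-1}\f'$, then $\f$ is proportional to $\f'$. So $\nu$ induces a closed embedding of $\P^{N-1}$, which is bi-Lipschitz by compactness. This gives (\ref{eq: spread}) with $b=N-1$, and $N-1>2N/d$ as $N\geq9$. Since $G_z$ is almost surely smooth, Lemma \ref{lemma: average} applies.

The volume in question is $\lesssim\int e^{-|\nu|^2}d\lambda$, with a constant independent of $\rho$. By (\ref{eq: average}) it is therefore
$$\lesssim\rho^{2M}\int_Ve^{-u_V(\xi,\zeta)}\,e^{-\rho^2|\xi|^2-|\zeta|^2}\,d\lambda(\xi,\zeta).$$
The function $e^{-u_V}$ is homogeneous of degree $-2N/d$ and $\dim V=(c+1)M$. In polar coordinates, the last integral thus becomes a constant times
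$$\int_{|\xi|^2+|\zeta|^2=1}e^{-u_V}\,\big(\rho^2|\xi|^2+|\zeta|^2\big)^{-\sigma}.$$
On the unit sphere we have $\rho^2|\xi|^2+|\zeta|^2\geq\max\{\rho^2,|\zeta|^2\}$. So, for $0\leq s\leq\sigma$, the integrand is at most $\rho^{-2(\sigma-s)}e^{-u_V}|\zeta|^{-2s}$. By Corollary \ref{cor: integrable} and homogeneity, $e^{-u_V}|\zeta|^{-2s}$ is integrable on the sphere if $s<\sigma+\eta$. We may therefore take $s$ arbitrarily close to $\sigma$, and $s=\sigma$ if $\eta>0$.
\end{proof}

\begin{theo} \label{theo: quasimaps}
Let $f$ be a smooth form of degree $d\geq2$ in $n\geq d^{m+1}$ variables and let $e\geq1$.
\begin{enumerate}
\item[(i)] We have $\lct(I)=M$. For every $q\geq1$, the jet scheme $J_{q-1}(Q)$ has pure codimension $qM$ in $\C^N[t]_q$.
\item[(ii)] If $n>d^{m+1}$, then $Q$ is an integral complete intersection of dimension $N-M$ with rational singularities.
\end{enumerate}
\end{theo}
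\begin{proof}
(i): By Proposition \ref{prop: volume}, $|F|^{-2\tau}$ is integrable on the unit ball for $\tau<M$. By homogeneity it is locally integrable on $\C^N$. So $\lct(I)\geq M$, and $J_{q-1}(Q)$ has codimension at least $qM$ by Theorem \ref{theo: lct and jets}. This scheme is non-empty and defined by $qM$ equations. Hence it has pure codimension $qM$, and $\lct(I)=M$.

(ii): By (i), $Q$ is a complete intersection and $\dim J_1(Q)=2\dim Q$. So $Q$ is generically smooth and therefore reduced. Its dualizing sheaf is generated by the form $\omega=d\f/dF$. Let $K$ be a compact subset of the smooth locus of $Q$ contained in the open unit ball. Using the $F_\gamma$ as part of a coordinate system near the points of $K$, we see that
$$\int_K|\omega\wedge\overline{\omega}|\lesssim\liminf_{\rho\to0}\rho^{-2M}\vol\{|\f|\leq1,\ |F(\f)|\leq\rho\},$$
with a constant independent of $K$. The right-hand side is finite by Proposition \ref{prop: volume}. By homogeneity, $\omega$ is square integrable on every bounded part of the smooth locus. So $\omega$ extends holomorphically to a resolution $\pi\colon\widetilde Q\to Q$, that is, $\pi_*\omega_{\widetilde Q}=\omega_Q$. As $Q$ is Cohen--Macaulay, Grauert--Riemenschneider vanishing and duality give $R\pi_*\mathcal{O}_{\widetilde Q}=\mathcal{O}_Q$ (cf. \cite[Lemma 5.12]{KM98}). Thus $Q$ is normal with rational singularities. Being a cone, it is connected and hence irreducible.
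\end{proof}

In terms of morphisms, Theorem \ref{theo: quasimaps} (ii) reads as follows.

\begin{cor}
Let $Y\subseteq\P^{n-1}$ be a smooth hypersurface of degree $d\geq2$ with $n>d^{m+1}$. For every $e\geq1$, the scheme $\Mor_e(\P^m,Y)$ of morphisms of degree $e$ is locally a complete intersection of the expected dimension, with canonical singularities.
\end{cor}
\begin{proof}
It is an open subscheme of $(Q\smallsetminus\{0\})/\C^\times$, and Gorenstein rational singularities are canonical.
\end{proof}

\begin{ex}
The inequality $n\geq d^{m+1}$ in (i) cannot be relaxed for large $e$. The $F_\gamma$ have degree $d$, so $\lct(I)\leq N/d$, and $N/(dM)$ tends to $n/d^{m+1}$ as $e\to\infty$. In (ii), equality cannot be allowed in general. For $m=1$ and $f=y_1y_2-y_3y_4$, the scheme $Q$ is reducible, since a map $\P^1\to\P^1\times\P^1$ of degree $e$ can have any bidegree $(a,e-a)$.
\end{ex}

\section{Iterated jet schemes} \label{sec: iterated}

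We are now ready to prove the main result. Although $Q$ may be reducible when $n=d^{m+1}$, this has no effect on the schemes $J_A(X)$. The reason is that the components of the jet schemes of $Q$ are invariant under $\GL_{m+1}$, whereas an $A$-jet singles out one point of $\P^m$.

\begin{theo} \label{theo: main}
Let $X\subseteq\A^n$ be the cone over a smooth complex hypersurface of degree $d\geq2$ in $\P^{n-1}$ and let $r\geq2$. The following are equivalent:
\begin{enumerate}
\item[(i)] $n\geq d^r$.
\item[(ii)] All $r$-fold iterated jet schemes of $X$ are of pure dimension.
\item[(iii)] For every local algebra $A$ of embedding dimension at most $r$, the scheme $J_A(X)$ is an integral complete intersection of dimension $(n-1)\dim A$.
\item[(iv)] For every local algebra $A$ of embedding dimension at most $r-1$, the scheme $J_A(X)$ is an integral complete intersection with rational singularities.
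\end{enumerate}
\end{theo}
\begin{proof}
Since $J_q(J_A(X))=J_{A[t]/(t^{q+1})}(X)$, Theorem \ref{theo: rational} gives (iii)$\Rightarrow$(iv) and (iv)$\Rightarrow$(ii). The implication (ii)$\Rightarrow$(i) is Proposition \ref{prop: necessary}. It remains to prove (i)$\Rightarrow$(iii).

Let $m=r-1$ and write $A$ as a quotient of $\C[x_1,\ldots,x_m,t]$, with all variables mapping into the maximal ideal. Choose $e\geq1$ and $q>d$ such that $t^q$ and all $x^\alpha$ with $|\alpha|>e$ vanish in $A$. With the notation of Section \ref{sec: quasimaps}, and again putting $x_0=1$, we have a commutative diagram
$$\begin{array}{ccc}
S_e^n[t]_q & \xrightarrow{\ \Phi\ } & S_{de}[t]_q\\[2pt]
{\scriptstyle\pi}\big\downarrow\phantom{\scriptstyle\pi} & & \phantom{\scriptstyle\pi'}\big\downarrow{\scriptstyle\pi'}\\[2pt]
A^n & \xrightarrow{\ f\ } & A
\end{array}$$
in which $\Phi(\f)=f(\f)\bmod t^q$ and the vertical maps are linear and surjective. By Theorem \ref{theo: quasimaps} (i), the scheme $J=\Phi^{-1}(0)=J_{q-1}(Q)$ has pure codimension $qM$.

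Let $Z$ be an irreducible component of $J_A(X)$. Then $\codim Z\leq\dim A$. On the cone $\pi^{-1}(Z)$, the map $\Phi$ takes values in $\ker\pi'$, a space of dimension $qM-\dim A$. So $J\cap\pi^{-1}(Z)$ is non-empty and has codimension at most
$$\codim Z+qM-\dim A\leq qM.$$
It follows that $\codim Z=\dim A$ and that $\pi^{-1}(Z)$ contains an irreducible component $J'$ of $J$. In particular, $J_A(X)$ is a complete intersection.

Suppose that $Z$ lies over the vertex of $X$. Then, for every $\f\in J'$, the tuple $\f|_{t=0}\in S_e^n$ vanishes at the point $(1:0:\ldots:0)$ of $\P^m$. The connected group $\GL_{m+1}$ preserves $J$ and hence $J'$. So $\f|_{t=0}$ vanishes on all of $\P^m$, that is, $\f=t\f'$. For such $\f$, the equation $\Phi(\f)=0$ means that $f(\f')\equiv0\bmod t^{q-d}$. By Theorem \ref{theo: quasimaps} (i) once more,
$$qM=\codim J'\geq N+(q-d)M,$$
and so $N\leq dM$. On the other hand, as $m\geq1$,
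$$dM=d\prod_{i=1}^m\frac{de+i}{i}<d^{m+1}\prod_{i=1}^m\frac{e+i}{i}\leq N,$$
which is a contradiction.

Thus every component of $J_A(X)$ meets $J_A(X\smallsetminus\{0\})$, which is smooth and irreducible since $n\geq4$. So $J_A(X)$ is irreducible and generically reduced. Being a complete intersection, it is reduced.
\end{proof}

For $r=2$, the theorem removes the genericity hypothesis from the conclusion on rational singularities in \cite{ISW}.

\begin{cor}
Let $X\subseteq\A^n$ be the cone over a smooth complex hypersurface of degree $d\geq2$. Then all jet schemes $J_q(X)$ have rational singularities if and only if $n\geq d^2$.
\end{cor}
\begin{proof}
If $n\geq d^2$, use Theorem \ref{theo: main} (iv). Conversely, assume that all $J_q(X)$ have rational singularities. They are then normal cones, hence irreducible, hence complete intersections of dimension $(n-1)(q+1)$. By Theorem \ref{theo: rational} their jet schemes are irreducible, and so $n\geq d^2$ by Proposition \ref{prop: necessary}.
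\end{proof}

\end{document}
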